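# Minimal cuts, Hopf's problem for CAT(0) groups, and semistability of Kazhdan groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that H²(G;ℤG) is free abelian for every CAT(0) group G. More strongly, the fundamental group at infinity of a one-ended CAT(0) group is semistable up to normal closure. We also prove that every finitely presented group with property (T) is semistable at infinity.

## 1. Introduction

A problem attributed to Hopf asks whether H²(G;ℤG) is free abelian for every finitely presented group G. By Geoghegan–Mihalik [GM], this holds exactly when the first homology at infinity of G is semistable. It would follow from the conjecture that the fundamental group at infinity is always semistable. See [Gb, Conjectures 4 and 5] and Mihalik's survey [M].

The main previous results relevant to CAT(0) groups give semistability for:

- hyperbolic groups (Bestvina–Mess, Bowditch, Levitt, Swarup; see [BM, Bo, Sw2]);
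- CAT(0) groups with isolated flats (Hruska–Ruane [HR]);
- CAT(0) groups with no rank one element (Geoghegan–Swenson [GS]);
- cocompactly cubulated groups (Shepherd [Sh]).

There are also results for Coxeter and Artin groups, combination theorems [M], and results on H² for relatively hyperbolic groups [MS]. To my knowledge, Hopf's problem was open both for CAT(0) groups and for Kazhdan groups. We settle both cases.

**Theorem A.** *Let a one-ended group G act geometrically on a proper CAT(0) space X, and let o∈X. For every r there is R such that every regular covering of X∖B(o,r) that is trivial outside some compact set is trivial over X∖B(o,R).*

Thus the normal subgroup of π₁(X∖B(o,r)) generated by loops outside B(o,R′) does not depend on R′≥R.

**Corollary B.** *For every CAT(0) group G, the group H²(G;ℤG) is free abelian. Equivalently, the Čech cohomology Ȟ¹(∂X;ℤ) of any CAT(0) boundary of G is free abelian.*

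**Theorem C.** *Every finitely presented group with property (T) has semistable fundamental group at infinity.*

Theorem A makes no assumption on flats, dimension or torsion. It does **not** give full π₁-semistability of CAT(0) groups, which would require the same statement for sections of irregular coverings.

**Method.** The key idea comes from Papasoglu–Swenson [PS]. Minimal cuts that do not cross form a tree, cuts that cross are grouped into "wheels", and Tits distance π controls the dynamics. The Rips machine then yields a splitting.

We apply this to minimal cuts in covering spaces. If Theorem A fails, there are such cuts of size λ→∞. Using Tits balls of radius π, we show that each interferes with only O(λ) of its translates. A limit is then a measured family of partitions, whose blocks of crossing partitions play the role of wheels.

Several other ideas are borrowed. Playing an ℝ-tree against accessibility is the strategy of [Bo, Sw2], and uncrossing and tracks come from [D, DD]. Lemma 4.2(e) is inspired by the counting lemma of [BeS]. Theorem C is related in spirit to [BS].

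## 2. Conventions and quoted results

Balls are closed. A *bundle* is a principal bundle with discrete structure group Π acting on the right, that is, a possibly disconnected regular covering. *VA* means virtually abelian, including finite. A group *splits relative to* a family 𝒬 if it acts on a simplicial tree without inversions or a global fixed point, with each member of 𝒬 fixing a vertex.

Let H act geometrically on a proper CAT(0) space X, and let 𝒬 be a finite family of finitely generated subgroups.

**(F1)** H is finitely presented. Its amenable subgroups are finitely generated and VA, and satisfy the ascending chain condition. A VA subgroup of rank k acts cocompactly on a k-flat. The union of the flats parallel to this one is a closed convex product 𝔼ᵏ×Z. See [AB] and [BH, II.2, II.7].

**(F2)** Closed Tits balls are compact in the cone topology [Ba, II.4]. If xᵢ→a and yᵢ→b with a,b∈∂X, and d(o,[xᵢ,yᵢ])→∞, then d_T(a,b)≤π. Indeed, by Alexandrov's lemma some point of [xᵢ,yᵢ] makes comparison angle at most π/2 at o with both endpoints, and one passes to the limit.

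**(F3)** Consider finitely many H-orbits of pairwise non-parallel axes, none bounding a flat half-plane. Write d_ℓ(x,ℓ′) for the diameter of the projection of {x}∪ℓ′ to ℓ. There is θ such that, for ℓ≠ℓ′, the projection of ℓ′ to ℓ has diameter at most θ, and min{d_ℓ(x,ℓ′), d_ℓ′(x,ℓ)}≤θ for all x. See [BFu, BBF, Si].

**(F4)** Say that B⊂H *divides* a coset P if P∩B and P∖B are both infinite. Suppose H does not split over a finite group relative to 𝒬. Then a subset with finite edge boundary that divides no coset hQ, Q∈𝒬, is finite or cofinite. This is the relative Stallings theorem [Sw1, DD].

**(F5)** Suppose H is non-amenable and acts isometrically on an ℝ-tree, with no global fixed point, with VA arc stabilizers, and with each Q∈𝒬 fixing a point. Then H splits over a VA subgroup relative to 𝒬. This is the relative Rips theorem [BF, §9], [Gu, §5]. By (F1) the action is stable, and the resulting edge groups are amenable, hence VA.

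**(F6)** If nonempty finite sets satisfy |AB|≤k|A|^{1/2}|B|^{1/2}, then A is covered by O_k(1) cosets of a virtually nilpotent subgroup [BGT, the Freiman-type theorem in §1].

## 3. Reduction to a rigid pair

Call C⊂X *wide* if it is the closed κ-neighbourhood of a closed convex product ℝ×Z with Z unbounded. Such a set has the following property.

**(W)** Any two points of C∖B(p,R+κ) are joined in C∖B(p,R) by a path made of at most seven geodesic segments.

To see this, project each point to ℝ×Z and move vertically away from the convex ball. Then move horizontally to a distant vertical line.

Suppose now that 𝒬 consists of infinite VA subgroups, and call their left cosets *peripheral*. If the parallel set of Q is ℝ×Z with Z bounded, call Q and its cosets *thin*. The *line* of hQ is then h(ℝ×{circumcentre of Z}). Parallel lines of this kind coincide, so (F3) applies to them. If Q is not thin, it preserves a wide set, and we call its cosets *wide*.

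An *r-admissible pair* (Y,σ) consists of a bundle Y over X∖B(o,r) and a section σ defined outside a compact set. We require that, on each thin line missing B(o,r), σ agrees near both ends with a single section over that line.

**Proposition 3.1.** *Suppose H does not split over a VA subgroup relative to 𝒬. For every r there is R such that, for every r-admissible pair (Y,σ), the section σ agrees outside a compact set with a section over X∖B(o,R).*

This is proved in §§4–7. We first deduce Theorem A and Corollary B.

### Proof of Theorem A

*Step 1: a maximal splitting.* Let Σ be a finite simplicial 2-complex with fundamental group G. Consider families of disjoint, pairwise non-parallel, two-sided tracks in Σ whose dual G-tree is minimal and has VA edge groups. The empty family is allowed. Their cardinality is bounded [D], so choose a largest one, with dual tree 𝒯.

We claim that no vertex group G_v splits over a VA subgroup relative to its incident edge groups. Suppose it does, with tree 𝒮. Take the tracks straight in each triangle, and map the region of the universal cover corresponding to v equivariantly to 𝒮. Send each boundary track to a vertex fixed by its stabilizer, vertices to vertices, and edge segments to geodesics.

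Each piece of the region in a triangle has at most three edge segments, on distinct sides. Pulling back midpoints of edges of 𝒮 therefore gives new two-sided tracks, disjoint from the old ones and with VA stabilizers. The group G_v is not elliptic in the enlarged dual tree.

Discard the tracks outside the minimal subtree, and discard parallel duplicates. All the old tracks can be kept, since 𝒯 is minimal. Some new track remains, since G_v is not elliptic. This contradicts maximality.

The edge groups of 𝒯 are infinite, because G is one-ended.

*Step 2: convex pieces* (compare [HR]). A partition of unity and barycentres give a continuous equivariant map φ:X→𝒯 taking compact sets into finite subtrees. Choose, equivariantly, a closed metric neighbourhood Z_e of a G_e-cocompact flat that contains the preimage of the midpoint of e.

A *halfspace* is the union of Z_e and the preimage of one of the two half-trees at this midpoint. It is convex, because a geodesic can leave and re-enter it only through the convex set Z_e.

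Let X_v be the intersection of all halfspaces whose half-tree contains v. It contains the preimage of the half-edges at v. It lies in the union of that preimage and the sets Z_e with e incident to v. So X_v is convex and G_v-cocompact, and these sets form a locally finite closed cover of X. Moreover X_v∩X_w⊂X_u whenever u∈[v,w].

*Step 3: halfspaces are one-ended.* The frontier of a halfspace lies in Z_e, and X is one-ended. Hence every end of the halfspace is represented by an end of Z_e. If there were two, G_e would be two-ended and would act cocompactly on the halfspace. This is impossible, since its image in 𝒯 is unbounded.

Let Y be a bundle over X∖B(o,r) with a section σ near infinity. If a metric neighbourhood of a halfspace misses B(o,r), it is convex and one-ended. So σ agrees near infinity with a single section over it.

*Step 4: gluing.* For all but finitely many v, the set X_v lies in a halfspace missing B(o,r), and Step 3 gives a section σ_v over X_v.

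For each remaining v, Step 3 gives the admissibility condition for all but finitely many incident edges. The exceptions do not depend on Y, so we may enlarge the deleted ball to meet their lines. Proposition 3.1 for G_v acting on X_v gives a section σ_v outside a ball B(o,R′) independent of Y.

Let v,w be the ends of an edge e, and let x∈X_v∩X_w⊂Z_e. The point x is within a uniform distance D of an axis of an element of G_e. The two rays from x asymptotic to this axis lie in X_v∩X_w. If d(o,x)>R′+2D, one of them misses B(o,R′). Since σ_v=σ=σ_w far along that ray, σ_v(x)=σ_w(x). The sections therefore glue outside B(o,R′+2D). ∎

### Proof of Corollary B

If G is one-ended, Theorem A shows that the images of H₁(X∖B(o,R′)) in H₁(X∖B(o,r)) stabilize. Now apply [GM].

In general G is the fundamental group of a finite graph of groups with finite edge groups and finite or one-ended vertex groups [D]. The vertex groups are CAT(0), by the construction in Step 2. The Mayer–Vietoris sequence gives

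H²(G;ℤG) ≅ ⊕_v H²(G_v;ℤG_v)⊗_{ℤG_v}ℤG,

which is free abelian. Finally, H²(G;ℤG)≅H²_c(X;ℤ)≅Ȟ¹(∂X;ℤ). ∎

## 4. Tits balls and shadows

Fix H, X, 𝒬 and r as in Proposition 3.1. **All constants, including those implicit in ≲, are independent of (Y,σ) and Π.**

Let ρ_R be radial projection of X̄=X∪∂X to B(o,R). For compact B⊂∂X, the sets

𝒩_R(B) = {x∈X̄ : d(o,x)>R and d(ρ_R x, ρ_R B)<1}

form a neighbourhood basis of B. Their complements are star-shaped about o.

**Lemma 4.1.** *For each closed Tits ball B of finite radius there is R such that every admissible bundle has a section over 𝒩_R(B)∩X.*

*Proof.* Put ρ=ρ_{r+3}. Transport of σ along rays gives σ(a)∈Y_{ρa}, depending continuously on a∈∂X. We claim that for some R the following holds: if a,a′∈B and d(ρ_R a,ρ_R a′)<2, then transport along [ρa,ρa′] carries σ(a) to σ(a′).

Otherwise there are counterexamples (Yᵢ,σᵢ,aᵢ,a′ᵢ) with aᵢ and a′ᵢ converging to the same point a. Join the centre of B to aᵢ by a Tits geodesic γᵢ. By Arzelà–Ascoli, a subsequence converges uniformly in the cone topology to a path γ ending at a.

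For large i the paths ργᵢ and ργ are 1-close. The section σᵢ lifts both, with the same initial point. So σᵢ(aᵢ) corresponds to σᵢ(a) under short transport. The same holds for a′ᵢ, a contradiction.

For x∈𝒩_R(B)∩X choose a∈B with d(ρ_R x,ρ_R a)<1. Transport σ(a) to ρx and then radially to x. By the claim this is a well-defined continuous section. ∎

If ∂X lies in a Tits ball of radius 10π, then X is one-ended and Lemma 4.1 proves Proposition 3.1. This includes the case where H is VA of rank at least 2. If H is two-ended, projection to an axis covers the complement of a fixed ball by two disjoint, simply connected, one-ended sets missing B(o,r). The proposition follows again. It is trivial for finite H.

**We may therefore assume that H is non-amenable and that no Tits ball of radius 10π is all of ∂X.**

Rescale so that the orbit Ho is 1-dense, and write x for both x∈H and the point xo. Choose a Cayley graph Γ whose generators include all h≠1 with d(o,ho)≤3 and generators of each Q∈𝒬. Take enough generators that filling the triangles makes Γ simply connected. Realize edges as geodesics, of length at most L.

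Each set H∩B(o,R) is connected in Γ. Choose κ₀ so that each thin coset lies in the κ₀-neighbourhood of its line, called its *tube*. Put K=H∩B(o,2r+2κ₀+L). Then Y pulls back to a covering of the complex Γ∖K. A section over vertices is *flat* if it is preserved by transport along edges.

**Lemma 4.2.** *Given κ≥κ₀, there are constants R₁ and D, finitely many sets Vⱼ⊂H (the* shadows*), and open sets Wⱼ and Uⱼ⊂Oⱼ⊂O′ⱼ in X̄, with the following properties. The Uⱼ cover ∂X, the closure of Oⱼ lies in O′ⱼ, and:*

*(a) Vⱼ is infinite and connected, contains H∩B(o,R₁)⊃K, and misses O′ⱼ∖B(o,R₁). Every segment from Uⱼ to Vⱼ meets B(o,D).*

*(b) Every admissible bundle has a section bⱼ over Wⱼ∩X. Every edge with an endpoint outside Vⱼ lies in Wⱼ and misses K.*

*(c) If a wide set C with constant κ meets O′ⱼ∖B(o,R₁), then C∖B(o,R₁−κ)⊂Wⱼ, and C∖B(o,R₁) misses Vⱼ.*

*(d) If a ray starts in O′ⱼ∖B(o,R₁+κ) and its distance from o is non-decreasing, then its κ-neighbourhood misses Vⱼ.*

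*(e) Let M⊂H be finite and connected, with 1∈M. For all but ≲|M| elements g, there is j with g⁻¹∈Uⱼ and g⁻¹M⊂Oⱼ∖B(o,R₁).*

*Proof.* Fix ξ∈∂X, and let B₁ and B be the closed Tits balls about ξ of radii π and 10π. Let W=𝒩_R(B) be given by Lemma 4.1. Choose W′=𝒩_{R′}(B) so that it misses a boundary point and the L-neighbourhood of W′∩X lies in W. The set

V⁰={x∈H : d(x,X∖W′)≤1}

is connected and infinite, because X∖W′ is star-shaped and contains a ray.

There are a neighbourhood O′ of B₁ and a radius R₀ with the following property. Every path of at most seven segments that starts in O′ and misses B(o,R₀) stays more than κ+1 from X∖W′. Otherwise (F2) gives a limit point outside W′ within Tits distance 8π of ξ.

Choose O=𝒩_{R₂}(B₁) with closure in O′, and put O⁰=𝒩_{2R₂}(B₁). By (F2) again, there are a neighbourhood U⊂O⁰ of ξ and a number D such that every segment from U to X∖O⁰ meets B(o,D).

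Take finitely many such U covering ∂X. Choose R₁ large, exceeding every R₀+2κ. Take a common D≥R₁, and put Vⱼ=V⁰ⱼ∪(H∩B(o,R₁)). Properties (a)–(d) follow.

For (e), let c_x be the unit speed geodesic from o to x∈M. For each integer k≥0 choose a maximal set A_k⊂{x∈M : d(o,x)≥k} for which the points c_x(k) are pairwise more than 1 apart. By convexity we can keep in A_k every member of A_{k−1} with d(o,x)≥k. When x first enters some A_k, call c_x(k) a *birth site*. There are at most |M| birth sites.

Fix a large integer t and then a much larger number m. Discard the ≲|M| elements g within distance m of M or of a birth site. For any other g, translate the picture by g⁻¹. The geodesics now start at z=g⁻¹, which lies in some U.

Suppose g⁻¹M⊄O. Then g⁻¹M contains an edge path x₀,…,x_p with x₀∈O⁰, with x₁,…,x_p∉O⁰, and with x_p∉O. The ρ_{R₂}-projections of its ends are at least 1/2 apart. Hence

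d(ρ_t x₀, ρ_t x_p) ≥ t/(2R₂). (1)

For i≥1 the segment [z,xᵢ] meets B(o,D). Put k=⌈d(z,o)⌉. Then c_{xᵢ}(k+t) is within 3D+1 of ρ_t xᵢ. It is also within 1 of c_a(k+t) for some a∈A_{k+t}.

By convexity c_a stays 1-close to c_{xᵢ} up to that time. There is no birth site nearby, so a∈A_k, and c_a(k)∈B(o,2D+2). The number of such a is bounded in terms of D alone.

Thus the points ρ_t xᵢ, i≥1, are covered by a bounded number of balls of radius 3D+2. Consecutive points ρ_t xᵢ are at most L apart. So their diameter is bounded independently of t, contradicting (1). ∎

**The section along a wide set.** Let C be wide with constant κ. It meets some Uⱼ∖B(o,R₁). By (c) and (W), we have σ=bⱼα near infinity in C for a single α∈Π. Put σ_C=bⱼα on C∖B(o,R₁).

By (W), σ_C is obtained by transporting σ from infinity inside C∖B(o,R₁−κ). So σ_C is a constant multiple of bⱼ for *every* j to which (c) applies.

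## 5. Minimal cuts

Fix an admissible pair (Y,σ). Consider sets S of vertices in the covering of Γ∖K that differ from the image of σ by a finite set. The *cost* of S is the size |∂S| of its edge boundary. Let λ be the least cost. We use the elementary inequality

|∂(A∖B)|+|∂(B∖A)| ≤ |∂A|+|∂B|, (2)

which holds edge by edge.

If S is a minimizer and 1≠α∈Π, then (2) shows that S∖Sα is also a minimizer. Repeating this gives a minimizer that meets each fibre at most once.

Let N be the finite set of vertices of Γ∖K whose fibre it misses. Non-amenability gives |N|≲|∂N|≲λ+1. Choose such a minimizer with |N| largest. Then **no proper subset of it is a minimizer**. Regard it as a partial section s.

An edge of Γ∖K is *cut* if s is defined at exactly one end, or is defined at both ends and is not flat along it. There are between λ/2 and λ cut edges. Let T consist of K, N and the endpoints of the cut edges, so that |T|≲λ+1.

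For a thin coset P there is a flat section σ_P on P∖K that equals σ near both ends. If the tube misses B(o,r), it comes from admissibility. Otherwise let f:X→ℝ be projection to the line, with f(o)=0. Then P∖K lies in {|f|>r+L}. Each half of this set is simply connected and misses B(o,r), and we extend σ from the corresponding end. Put

E_P={x∈P∖K : s(x) is undefined or differs from σ_P(x)}, M=T∪⋃_{P thin}E_P.

**Lemma 5.1.** *M is connected, and |M|≲λ+1.*

*Proof.* By (W), a set with finite edge boundary never divides a wide coset. So when applying (F4) we need only check thin cosets.

*Connectivity.* Suppose M₁ is a component of M not containing K. It contains a cut edge. Extend s arbitrarily over M₁.

On edges meeting M₁, record the Π-valued discrepancy of s under transport. Put 1 on all other edges. This is a cocycle on the simply connected complex Γ. Hence there is u:H→Π, constant along edges not meeting M₁, such that su is flat along edges meeting M₁.

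A path in a thin coset enters and leaves M₁ from vertices where s=σ_P. Since σ_P is flat, u has the same value at these two vertices. So no level set of u divides a peripheral coset. By (F4) we can normalize u to be 1 outside a finite set. Then su is a competitor of smaller cost, a contradiction.

*Each x∈E_P projects within a uniform distance c of the projection of T to the line ℓ of P.* Suppose this fails for a large c. Let f be the projection, normalized so that f(x)=0 and f(K)<−c.

The set {f>−c/2} is simply connected and misses B(o,r). Let b be the section over it with b(x)=s(x). Vertices with |f|≤c/4 are joined to x in this set by edge paths missing T: follow projection segments, and then ℓ. So s=b at these vertices. Hence

B={y∈H : f(y)≥0, and s(y) is undefined or differs from b(y)}

has finite boundary and lies in {f>c/4}. Since σ_P(x)≠b(x), the set B contains the positive end of P. It does not contain the negative end.

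Suppose a thin coset with a different line meets B. By (F3) its tube lies in {f>0}, so admissibility shows that B does not divide it.

Let h∈H translate ℓ in the positive direction. Then B∖hB divides no peripheral coset and is not cofinite, so it is finite. As B⊂⋃_{k≥0}hᵏ(B∖hB), the set B lies within bounded distance of ℓ. The finite sets B∩{f≤t} therefore have bounded boundary and unbounded size. This contradicts non-amenability.

*Counting.* Order T. Call a point of T *new for ℓ* if its projection to ℓ is more than 2θ from those of all earlier points. Let n_ℓ be the number of such points. The previous step gives |E_P|≲n_ℓ.

A point y can be the third or later new point for at most one line. Suppose it is so for ℓ≠ℓ′. One of two earlier new points for ℓ′, say y′, has d_ℓ′(y′,ℓ)>θ. Then d_ℓ(y′,ℓ′)≤θ by (F3), and so d_ℓ(y,ℓ′)>θ. By symmetry d_ℓ′(y,ℓ)>θ, contradicting (F3).

Thus Σ_ℓ max(n_ℓ−2,0)≤|T|. If E_P≠∅ then P meets T, and there are ≲|T| such cosets. Each line belongs to boundedly many cosets. The bound on |M| follows. ∎

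If λ is bounded independently of (Y,σ), then M lies in a fixed ball. Outside that ball s is flat, and it extends over the open balls of radius 3/2 about orbit points to the required section. **So it suffices to bound λ.**

### Uncrossing

Let M⁺ be a neighbourhood of M in Γ of fixed radius. Call g,g′∈H *unlinked* if d(g,g′)>2D and both g⁻¹g′ and its inverse satisfy the conclusion of Lemma 4.2(e) for M⁺. Then

g and g′ are linked if and only if g⁻¹g′∈𝔅, where |𝔅|≲λ+1. (3)

For an unlinked pair, translate all the data by g and by g′. Write s, M, σ_P for the first translate and s′, M′, σ′_P for the second.

Lemma 4.2 supplies shadows V∋g and V′∋g′ with V∩M′=V′∩M=∅. They are disjoint: by (a), points of V are strictly closer to g than to g′, and the reverse holds on V′.

Let b and b′ be the sections given by (b). The connected set V′ misses M, so after multiplying b by a constant we have s=b on V′ and its neighbours. Similarly we arrange s′=b′ on V and its neighbours. (This step needs the covering to be regular.)

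**Lemma 5.2.** *Let x∉V∪V′. If s(x) is defined and differs from b(x), then s′(x) is defined and equals b′(x). The symmetric statement also holds.*

*Proof.* Fix α≠1 and put

A={x∉V : s(x)=b(x)α},

A′={x∉V′ : s′(x) is undefined or differs from b′(x)}.

We must show that I=A∩A′ is empty. It has no neighbour in V∪V′. Every edge leaving it is cut by s or s′, so its boundary is finite.

For a thin coset P, the set I∩P differs by a finite set from

J={y∈P∖(V∪V′) : σ_P(y)=b(y)α and σ′_P(y)≠b′(y)}.

Let y′∈P be adjacent to a point of J. If y′∈V′, then σ_P(y′)=b(y′)α≠s(y′), so y′∈M, which is impossible. Likewise y′∉V. Hence y′∈J by flatness.

So J is empty or all of P, and I does not divide P. Since I misses the infinite set V, (F4) shows that I is finite.

Delete the points s(I) from the first minimizer, and add the points b′(I) to the second. By (2), applied to A and A′ on the edges meeting I, the sum of the costs does not increase. So both new sets are minimizers. The first is a subset of the original one, so I=∅. ∎

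Now let Q be any infinite finitely generated subgroup preserving a wide set C. Enlarge C so that it contains Q and a Q-invariant family of edge paths joining x to xq, for x∈Q and q a generator of Q. Use Lemma 4.2 with the constant of C.

For the translate by g, let E_g be the finite set of x∈Q such that x∈B(g,R₁), or s(x) is undefined, or s(x)≠σ_C(x). Then E_{qg}=qE_g for q∈Q.

**Lemma 5.3.** *For each x∈Q we have #{g : x∈E_g}≲λ+1, with a constant depending on Q and C.*

*Proof.* By equivariance it suffices to treat one x. Choose M⁺ so large that it contains H∩B(o,R₁), and so that y∈gM⁺ whenever y∈E_g and yq∉E_g for a generator q. Every nonempty E_g has such a boundary point y. So these sets form finitely many Q-orbits.

Choose g with |E_g| largest, and choose x∈E_g with xq∉E_g. Suppose that x∈E_{g′}, that g and g′ are unlinked, and that x∉g′M⁺. The last two conditions exclude only ≲λ+1 elements g′, so it suffices to reach a contradiction. Note that xq∈E_{g′} and that s′(x) is defined.

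The set C meets both gM⁺ and g′M⁺, so Lemma 4.2(c) applies to both translates. Thus σ_C=bα on C∖B(g,R₁), and this set misses V. Likewise σ′_C=b′α′ on C∖B(g′,R₁), which misses V′. Lemma 5.2 at a distant point of Q shows that α=1 or α′=1.

- Suppose α′≠1. Each y∈Q∖E_{g′} has s′(y)≠b′(y). So y∉V and s(y)=b(y)=σ_C(y). Hence E_g⊂E_{g′}. The inclusion is strict because of xq, contradicting the choice of g.
- Suppose α≠1. The same argument gives E_{g′}⊂E_g, which fails at xq.
- Suppose α=α′=1. Then s′(x)≠b′(x). So x∉V and s(x)=σ_C(x), contradicting x∈E_g. ∎

## 6. The limit

Suppose there are admissible pairs with λₙ→∞. Fix a non-principal ultrafilter. Give the ultrapower of H the Loeb measure ν, in which an internal set ∏Aₙ has measure lim |Aₙ|/λₙ. Left multiplication by H preserves ν.

Sets of finite measure can be approximated by internal sets. So, by Følner's criterion,

a subgroup preserving a set of finite positive measure is amenable. (4)

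A point ω=(gₙ) represents the translates gₙsₙ. Let Ω be the set of ω such that gₙ→∞ and some fixed edge of Γ is cut by gₙsₙ for almost all n. This set is invariant and σ-finite. It has positive measure, since sₙ has at least λₙ/2 cut edges.

Let Γ̂ be obtained from Γ by coning off each peripheral coset, and let Ĥ be its vertex set. This is a simply connected cocompact 2-complex. Each edge has finite stabilizer and lies in finitely many triangles.

For ω∈Ω and x∈H, transport gₙsₙ(x) to the fibre over 1. Since gₙ→∞, the result in the ultraproduct of the fibres does not depend on the path. Call it the *label* l_ω(x). It is undefined if x∈gₙNₙ for almost all n. Label each cone vertex in the same way, using σ_P for a thin coset and σ_C for a wide one.

By Lemmas 5.1 and 5.3, for each edge of Γ̂ only a finite measure of ω give its ends different or undefined labels.

Fix one system of shadows suitable for all the peripheral cosets, and take M⁺=M. Call ω and ω′ *linked* if gₙ and g′ₙ are linked for almost all n. By (3), the set of points linked to a given ω has uniformly bounded measure.

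**Lemma 6.1.** *For unlinked ω,ω′∈Ω there are labels b,b′ such that, for every x∈Ĥ, if l_ω(x) is defined and differs from b then l_ω′(x)=b′. The symmetric statement also holds.*

*Proof.* Take the labels of the sections b and b′ in Lemma 5.2. The set g′ₙMₙ⊂gₙOⱼ meets a fixed bounded set, and gₙ→∞. So every fixed bounded set lies in gₙ(O′ⱼ∖B(o,R₁+κ)) for almost all n, and hence misses V. The same holds for V′. This proves the statement for x∈H.

For a wide coset, σ_C and σ′_C are constant multiples of b and b′. Apply Lemma 5.2 at a distant point of the coset, which is outside V∪V′ by Lemma 4.2(c).

For a thin coset P, suppose σ_P(x)≠b(x) at a fixed x∈P. By Lemma 4.2(d), some edge ray in P from x misses V, and σ_P≠b all along it. This ray also misses V′, since a point of it in V′ would belong to E_P⊂M. Far along the ray we have s=σ_P≠b, so σ′_P=s′=b′ there. By flatness σ′_P(x)=b′(x). ∎

Let Ω̃ be the space of pairs (ω,l) with l a label attained by ω. Give it the measure ν times counting measure. The group H acts on Ω̃ preserving this measure. By (4), every nonzero vector of L²(Ω̃) has amenable stabilizer.

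**Lemma 6.2.** *If Ω′⊂Ω is invariant and has positive measure, then ν{ω∈Ω′ : l_ω(x)≠l_ω(1)} is unbounded for x∈H.*

*Proof.* Suppose it is bounded. Let F_x be the indicator of the graph of ω↦l_ω(x) over Ω′. These functions form a bounded orbit in the affine Hilbert space F₁+L². Its circumcentre is invariant and lies in their closed convex hull.

So over each ω at most one label has weight greater than 1/2. The set of ω with no such label is invariant and has finite measure, so it is null by (4). We obtain an equivariant choice of label z(ω), equal to l_ω(1) outside a set of finite measure.

Write z(ω)=l_ω(x(ω)), with x(ω)=1 outside that set, and put x(ω)=1 outside Ω′. Up to a set of measure ε, the function x agrees with an internal function (xₙ) of finite range.

Replace sₙ(g⁻¹) by the transport of sₙ(g⁻¹xₙ(g)) along the translate of a fixed path from xₙ(g) to 1. Make no change for the boundedly many g where this path meets K. This is a finite modification of sₙ.

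By equivariance of z, the modification removes the cut edges represented by Ω′ and leaves all other edges unchanged, up to an error ≲ελₙ. The removed edges make up a fixed positive fraction of the cost. For small ε this contradicts minimality. ∎

We now fill in the undefined labels. Enumerate H as z₀=1, z₁, z₂, …. For x∈H let l*_ω(x) be the first defined label among the l_ω(xzᵢ). Keep the labels of cone vertices. Let 𝔭_ω be the resulting partition of Ĥ. It depends equivariantly on ω.

Call two partitions *compatible* if some part of one and some part of the other together cover Ĥ. Otherwise they *cross*. A partition with three or more parts crosses itself.

**Unlinked points have compatible partitions.** Indeed, suppose l*_ω(x)≠b and l*_ω′(x)≠b′. Lemma 6.1 excludes this at cone vertices. For x∈H, let the two labels come from indices i≤i′, say. Lemma 6.1 gives l_ω′(xzᵢ)=b′. So i′=i and l*_ω′(x)=b′, a contradiction.

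Define an invariant pseudometric on Ĥ by

δ(x,y)=ν{ω : 𝔭_ω separates x from y}.

It is finite. If v_x is the indicator of the graph of ω↦l*_ω(x), then

2δ(x,y)=‖v_x−v_y‖₂²=‖v_x−v_y‖₁.

Filling in changed each label on a set of uniformly bounded measure. So Lemma 6.2 also holds for l*. By Lemma 5.3,

a finitely generated subgroup preserving a wide set has δ-bounded orbits. (5)

## 7. Constructing a splitting

**Lemma 7.1.** *Let t be an invariant pseudometric on Ĥ that is unbounded on H and satisfies the four-point condition of tree metrics. Suppose t(x,y)=‖a_x−a_y‖² for an equivariant map a to an affine Hilbert space. Suppose that nonzero vectors of the linear representation have amenable stabilizers. Then H splits over a VA subgroup relative to 𝒬.*

*Proof.* The group H acts without a fixed point on the ℝ-tree spanned by (Ĥ,t). Each Q∈𝒬 fixes a cone vertex.

Suppose a subgroup A fixes an arc of length η>0 contained in [x,y]. For h∈A, the inner product ⟨a_x−a_y, a_{hx}−a_{hy}⟩ is the length of [x,y]∩[hx,hy], which is at least η. So the closed convex hull of the A-orbit of a_x−a_y misses 0. Its shortest vector is A-invariant, so A is amenable. Apply (F1) and (F5). ∎

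We construct such a t. This contradicts the hypothesis of Proposition 3.1.

Give the set of partitions of Ĥ the topology of agreement on finite sets. Let 𝔖 be the support of the distribution of 𝔭_ω among the nontrivial partitions.

If no two members of 𝔖, equal or not, cross, then they are pairwise nested two-part partitions. In that case t=2δ satisfies Lemma 7.1. So assume that some crossing occurs.

### Blocks

A *block* is a connected component of the crossing graph on 𝔖 that contains an edge or a loop. By compactness, crossing is witnessed on a finite subset of Ĥ, so it is an open condition. Hence blocks are open in 𝔖, and there are countably many.

For a block c, let Ω_c={ω : 𝔭_ω∈c}, which has positive measure. Let δ_c be its contribution to δ, and let H_c be the stabilizer of c. Then Σ_c δ_c≤δ. Let 𝔭_c be the common refinement of the members of c. Its parts are the classes of the relation δ_c=0.

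**Lemma 7.2.** *For distinct blocks c and c′, the partitions 𝔭_c and 𝔭_c′ are compatible.*

*Proof.* Let 𝔞 be compatible with every 𝔭∈c. For each 𝔭 choose parts A_𝔭 of 𝔞 and B_𝔭 of 𝔭 that cover Ĥ. If A_𝔭≠A_𝔮, then B_𝔭∪B_𝔮=Ĥ, so 𝔭 and 𝔮 do not cross. Hence A_𝔭 is constant on c. Its complement lies in one part of 𝔭_c, so 𝔞 is compatible with 𝔭_c.

Apply this first to each 𝔞∈c′. Then apply it to 𝔞=𝔭_c and the block c′. ∎

**Lemma 7.3.** *Every finitely generated subgroup of H_c is amenable or has δ-bounded orbits.*

*Proof.* For a VA subgroup A, an *A-sheet* is an A-invariant set Z⊂Ω_c of positive measure such that gZ∩Z is null for every g∉A.

*Sheets exist.* A *crossing rectangle* is a pair U,U′ of preimages in Ω_c of nonempty open subsets of c, such that every partition from U crosses every partition from U′. Choose internal subsets ∏Uₙ⊂U and ∏U′ₙ⊂U′ of finite positive measure. All pairs from them are linked, so Uₙ⁻¹U′ₙ⊂𝔅ₙ for almost all n.

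By (3) and (F6), a definite fraction of Uₙ lies in a coset Gₙxₙ with Gₙ virtually nilpotent. Let A consist of the elements of H_c that lie in Gₙ for almost all n. It is locally virtually nilpotent, hence VA by (F1). The set Ω_c∩∏Gₙxₙ is an A-sheet.

Choose a sheet whose group A has least rank.

*A is infinite.* Suppose A is finite. Since the translates of the sheet are essentially disjoint, the number of edges of Γ̂ separated by 𝔭_ω has finite integral over the sheet. By (F4), for almost every ω in the sheet, one part is cofinite in H.

So for some m, the invariant set of ω for which one part omits at most m elements of H has positive measure. If x is omitted, some edge within distance m of x is separated. Hence this set makes a bounded contribution to δ on H, contradicting Lemma 6.2.

*H_c commensurates A.* If an A₁-sheet and an A₂-sheet meet in positive measure, their intersection is an (A₁∩A₂)-sheet. So if both groups have least rank, they are commensurable.

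Let Z* be the essential union of all sheets whose groups are commensurable with A. Suppose U,U′ is a crossing rectangle and ν(U∩Z)=ε>0 for one such sheet Z, with group A₁. (If this measure is infinite, take ε=1.) For ω′∈Ω put

J(ω′)={gA₁ : ν{ω∈gZ : 𝔭_ω crosses 𝔭_ω′}≥ε}.

This set is finite by (3), and it depends measurably and equivariantly on ω′. For ω′∈U′ it contains the coset A₁.

Each level set {J=J₀} of positive measure with A₁∈J₀ is a sheet for the stabilizer of J₀. That stabilizer is virtually contained in A₁, so by minimality of the rank it is commensurable with A. Thus U′⊂Z* up to a null set. By symmetry U⊂Z* as well.

Following chains of crossings, we get Z*=Ω_c up to a null set. For h∈H_c, the h-translate of our A-sheet therefore meets a sheet whose group is commensurable with A. So hAh⁻¹ is commensurable with A.

It follows that H_c preserves the parallel set 𝔼ᵏ×Z′ of an A-flat, where k≥1. If k=1 and Z′ is bounded, then H_c is virtually cyclic. Otherwise this set is wide, and (5) applies. ∎

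### Walls

For a block c, consider the edges of Γ̂ whose ends lie in different parts of 𝔭_c. Call two such edges adjacent if they lie in a common triangle. A *wall* F is a connected component for this relation, together with its block c. Its *regions* are the components of the 1-skeleton of Γ̂ after the edges of F are deleted.

The function sending a vertex to its part takes values in the free abelian group on the parts of 𝔭_c. Its coboundary, restricted to F and extended by zero, is a cocycle. So it is the coboundary of a function ψ_F.

The edges of F form a connected graph, so we can normalize ψ_F to send each vertex of F to its part. On each region R, the function ψ_F is then constant, equal to a part u(R). Summing over the walls of c gives

part(y)−part(x)=Σ_F (ψ_F(y)−ψ_F(x)). (6)

**Lemma 7.4.** *Distinct walls F and F′ have regions R and R′ with R∪R′=Ĥ.*

*Proof.* Suppose first that the walls belong to the same block. Then F′ lies in one region R of F, and F lies in one region R′ of F′. An edge leaving R belongs to F, so it lies in R′, and vice versa. No edge leaves R∪R′, so R∪R′=Ĥ.

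Otherwise, by Lemma 7.2, their blocks have parts B and B′ with B∪B′=Ĥ. Every edge of F′ has an end outside B′. These ends lie in B, and they are joined to one another inside B through the triangles of F′. So they lie in one region R of F. Similarly, the vertices of F outside B lie in one region R′ of F′.

Suppose an edge xy has x∉R∪R′ and, say, y∈R. It belongs to F. Since x∉R′ we have x∈B, so y∉B and y∈R′. Then the edge also belongs to F′, and the same reasoning gives y∉B′. This contradicts B∪B′=Ĥ. ∎

Thus all regions are pairwise nested. For any invariant weights w≥0, the function

t(x,y)=Σ_{(F,R)} w(F,R)·|1_R(x)−1_R(y)| (7)

satisfies the four-point condition, provided it is finite. It is a squared distance in a weighted ℓ² space. To apply Lemma 7.1, we need t to be finite and unbounded on H, and each pair (F,R) of positive weight to have amenable stabilizer.

Call a wall *branching* if one of its triangles has vertices in three different parts. In any other triangle of a wall, the two wall edges join the same pair of parts. So in a non-branching wall all edges join the same two parts.

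By Lemma 7.2, a triangle has three different parts for at most one block. There are finitely many orbits of triangles. Hence there is η>0 such that δ_c(e)≥η for every edge e of every branching wall of every block c.

Since Σ_c δ_c(e) is finite, each edge lies in finitely many branching walls. Each branching wall is therefore finite modulo its stabilizer. This stabilizer acts properly and cocompactly on the connected, locally finite adjacency graph of the wall, so it is finitely generated.

**Case 1: for every wall F, the parts u(R) form a δ_c-bounded set.** For a part u, let v_u be the restriction of v_x over Ω_c, for any x∈u. Let z_F be the circumcentre of the vectors v_{u(R)}, and put

w(F,R)=‖v_{u(R)}−z_F‖₂².

If this weight is positive, the stabilizer of (F,R) fixes a nonzero vector of L²(Ω̃), so it is amenable.

A non-branching wall through an edge e contributes δ_c(e) to t(e). Each block has at most one wall through e, and only finitely many branching walls contain e. So t is finite.

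For two regions R,R′ of F, with parts u,u′, we have

‖v_u−v_u′‖₁=‖v_u−v_u′‖₂²≤2(w(F,R)+w(F,R′)).

With (6) and the triangle inequality in L¹, this gives Σ_c δ_c≤t. So t is unbounded on H, by Lemma 6.2 applied to ⋃Ω_c.

**Case 2: the parts of some wall F form an unbounded set.** Then F is branching, and its stabilizer has unbounded orbits. By Lemma 7.3 this stabilizer is amenable, so it has infinite index in H. Give weight 1 to the regions of all translates of F, and weight 0 to all others. Then t is finite, and the relevant stabilizers are amenable.

Suppose t is bounded on H. The circumcentre of the orbit in ℓ² equivariantly assigns, to the regions of each translate of F, non-negative numbers of sum at most 1. It differs by an ℓ² vector from the indicator of the regions containing the identity.

There are infinitely many translates, so one of them has a region R with value greater than 1/2. Its stabilizer fixes R, and hence fixes u(R). This contradicts unboundedness of its orbits.

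In both cases Lemma 7.1 gives a splitting, contrary to hypothesis. So λ is bounded. This proves Proposition 3.1, and with it Theorem A and Corollary B. ∎

## 8. Proof of Theorem C

Let G be infinite, finitely presented and Kazhdan. Then G is non-amenable and one-ended. Let Γ be a Cayley graph that becomes simply connected when its triangles are filled.

Fix a finite set K with connected complement, and a proper base ray. For any larger finite set K′ with connected complement, let Y be the covering of Γ∖K corresponding to the image of π₁(Γ∖K′), based along the ray. It has a section σ over Γ∖K′.

Choose a lift s of every vertex outside K, equal to σ outside a finite set, with the least number λ of non-flat edges. We show that these edges lie in a finite set K₁ independent of K′. Then s is a section over Γ∖K₁. So the image of π₁(Γ∖K₁) in π₁(Γ∖K) lies in that of π₁(Γ∖K′) for every K′, which is semistability.

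*The number λ is bounded.* Otherwise form Ω, the labels on G, and Ω̃ as in §6. The proof of Lemma 6.2 uses only transport, non-amenability and minimality under finite modifications. So it applies to these possibly irregular coverings. It shows that x↦F_x−F₁ is an unbounded cocycle in L²(Ω̃), contradicting property (T).

*The non-flat edges stay near K.* Let T₁ be a component of the subgraph spanned by their endpoints. It has at most 2λ vertices, so there are finitely many possibilities for it up to translation. Suppose it is very far from K. Then Y is trivial over a large neighbourhood of T₁, and there s is a function f to the fibre.

Regard f as taking values in the free abelian group on the fibre. Its coboundary on the edges of T₁, extended by zero, is a cocycle on Γ. So it is the coboundary of a function u. By one-endedness we may take u to have finite support I. Since there are finitely many possibilities for T₁, the set I lies within a bounded distance of T₁, inside the neighbourhood where Y is trivial.

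The difference u−f is constant on T₁, and every edge leaving I lies in T₁. So f takes a single value on the outer neighbours of I. Reset f to this value on I. Every edge meeting I becomes flat, and every previously non-flat edge of T₁ meets I. This lowers λ, a contradiction. ∎

## References

- [AB] S. Adams, W. Ballmann, *Amenable isometry groups of Hadamard spaces*, Math. Ann. 312 (1998).
- [Ba] W. Ballmann, *Lectures on Spaces of Nonpositive Curvature*, Birkhäuser, 1995.
- [BBF] M. Bestvina, K. Bromberg, K. Fujiwara, *Constructing group actions on quasi-trees and applications to mapping class groups*, Publ. Math. IHÉS 122 (2015).
- [BeS] I. Benjamini, O. Schramm, *Recurrence of distributional limits of finite planar graphs*, Electron. J. Probab. 6 (2001).
- [BF] M. Bestvina, M. Feighn, *Stable actions of groups on real trees*, Invent. Math. 121 (1995).
- [BFu] M. Bestvina, K. Fujiwara, *A characterization of higher rank symmetric spaces via bounded cohomology*, GAFA 19 (2009).
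- [BGT] E. Breuillard, B. Green, T. Tao, *The structure of approximate groups*, Publ. Math. IHÉS 116 (2012).
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [BM] M. Bestvina, G. Mess, *The boundary of negatively curved groups*, J. Amer. Math. Soc. 4 (1991).
- [Bo] B. Bowditch, *Treelike structures arising from continua and convergence groups*, Mem. Amer. Math. Soc. 662 (1999).
- [BS] U. Bader, R. Sauer, *Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group*, arXiv:2407.19783.
- [D] M. Dunwoody, *The accessibility of finitely presented groups*, Invent. Math. 81 (1985).
- [DD] W. Dicks, M. Dunwoody, *Groups Acting on Graphs*, Cambridge, 1989.
- [Gb] C. Guilbault, *Ends, shapes, and boundaries in manifold topology and geometric group theory*, arXiv:1210.6741.
- [GM] R. Geoghegan, M. Mihalik, *Free abelian cohomology of groups and ends of universal covers*, J. Pure Appl. Algebra 36 (1985).
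- [GS] R. Geoghegan, E. Swenson, *On semistability of CAT(0) groups*, arXiv:1707.07061.
- [Gu] V. Guirardel, *Actions of finitely generated groups on ℝ-trees*, Ann. Inst. Fourier 58 (2008).
- [HR] G. C. Hruska, K. Ruane, *Connectedness properties and splittings of groups with isolated flats*, Algebr. Geom. Topol. 21 (2021).
- [M] M. Mihalik, *A manual for ends, semistability and simple connectivity at infinity for groups and spaces*, arXiv:2507.17060.
- [MS] M. Mihalik, E. Swenson, *Relatively hyperbolic groups with free abelian second cohomology*, arXiv:1812.08893.
- [PS] P. Papasoglu, E. Swenson, *Finite cuts and CAT(0) boundaries*, arXiv:1807.04086.
- [Sh] S. Shepherd, *Semistability of cubulated groups*, arXiv:2203.11244.
- [Si] A. Sisto, *Contracting elements and random walks*, J. Reine Angew. Math. 742 (2018).
- [Sw1] G. A. Swarup, *Relative version of a theorem of Stallings*, J. Pure Appl. Algebra 11 (1977).
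- [Sw2] G. A. Swarup, *On the cut point conjecture*, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).
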